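\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition}{Definition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\trans}[1]{#1^\intercal}
\newcommand{\umv}{\trans{\mathsf{u}}\mathsf{Mv}}
\newcommand{\ceil}[1]{\left\lceil #1\right\rceil}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\diag}{diag}

\title{Almost Polynomial Non-Rigidity of Rank One Matrices and\\ Succinct Matrix-Vector Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Natarajan Ramamoorthy and Rashtchian proved that every subspace of dimension $n/2$ is at Hamming distance $\Omega(\sqrt n)$ from some $\sqrt n\times\sqrt n$ binary matrix of rank one. They left open whether the true distance is $\Omega(n)$, and whether the vector-matrix-vector problem needs $\Omega(n)$ probes in linear space. We show that both bounds fail by an almost polynomial factor. Over every fixed finite field, there is a subspace of dimension
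\[
r=n^{1-1/(\log\log n)^{O(1)}}
\]
that is within distance $r$ of every rank one matrix. Moreover, if a matrix $M$ is stored verbatim together with $r$ linear functions of its entries, then any product $Mv$ is determined by these values and $r$ entries of $M$, chosen non-adaptively. To our knowledge, published data structures for this problem over $\F_2$ save only polylogarithmic factors, even with polynomial space. The main step uses the Frobenius map to replace one arbitrary vector by tensor products of many shorter vectors, at almost no cost in dimension or sparsity.
\end{abstract}

\section{Introduction}

A matrix is \emph{rigid} when its rank cannot be made small by changing a few entries in each row. Valiant introduced the notion in order to prove circuit lower bounds~\cite{Valiant}. It also governs data structures. Dvir, Golovnev, and Weinstein showed that strong lower bounds for linear data structures yield rigid matrices~\cite{DGW}, and Natarajan Ramamoorthy and Rashtchian showed that rigidity is exactly query time in the \emph{systematic linear model}~\cite{NR}. In this model the input is kept as it is, and a few linear functions of it are stored on the side.

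The main example in~\cite{NR} is the set of rank one matrices. It is the query set of the vector-matrix-vector problem, in which we store a matrix $M$ with $n$ entries and later must compute $\trans{u}Mv$. This problem is a natural candidate for maximal hardness. Its Boolean version underlies the online matrix-vector conjecture~\cite{HKNS}, and over exponentially large fields, computing $Mv$ in linear space requires reading a constant fraction of the memory~\cite{CGL}. Over $\F_2$, the known lower bounds are about $\sqrt n$, while table lookup gives $n/\mathrm{polylog}(n)$ using superlinear space.

We prove that this candidate is far from maximally hard. The redundancy and the query time can simultaneously be made $n^{1-1/(\log\log n)^{O(1)}}$. The saving exceeds $2^{(\log n)^{1-\epsilon}}$ for every constant $\epsilon>0$. The data structure is systematic, linear, deterministic, and non-adaptive, and it returns all of $Mv$.

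\subsection{Rigid sets and the systematic linear model}

We use the set version of rigidity, due to Alon, Panigrahy, and Yekhanin~\cite{APY}.

\begin{definition}[Rigid Set]
We call $Q\subseteq\F_2^n$ $(r,t)$-rigid if no subspace of dimension at most $r$ is at Hamming distance less than $t$ from every member of $Q$.
\end{definition}

\begin{definition}[Systematic Linear Model]
A data structure with redundancy $r$ stores its input $x$ and $r$ fixed linear functions of $x$. It has query time $t$ if, for each $a\in Q$, the inner product $\langle a,x\rangle$ is a linear combination of the $r$ stored values and at most $t$ coordinates of $x$. The least possible $t$ is written $T(Q,r)$.
\end{definition}

By~\cite[Theorem 1]{NR}, the statements ``$Q$ is $(r,t)$-rigid'' and ``$T(Q,r)\ge t$'' are equivalent. A query can afford to read all the redundant bits when $r\le t$. In that case we also get a data structure in the cell probe model, with $n+r$ bits of memory and at most $2t$ bit probes. All of these models count probes and treat computation as free.

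\subsection{The vector-matrix-vector problem}

Let $\Upsilon\subseteq\F_2^n$ consist of the matrices $u\trans{v}$ with $u,v\in\F_2^{\sqrt n}$. Since $\trans{u}Mv=\langle u\trans{v},M\rangle$, this is the query set of the vector-matrix-vector problem, or $\umv$ problem.

Chakraborty, Kamma, and Larsen proved $t\cdot r=\Omega(n^{3/2}/\log n)$ for systematic data structures with $\sqrt n\le r\le n/4$~\cite{CKL}. For linear ones, the logarithm was removed in~\cite{NR}. That paper also gives an $\Omega(\sqrt n)$ cell probe lower bound in linear space, strengthening a result of Chattopadhyay, Kouck\'y, Loff, and Mukhopadhyay~\cite{CKLM}. It raises two questions.
\begin{enumerate}
\item Does some subspace, say of dimension $n/2$, come within distance $o(n)$ of all of $\Upsilon$?
\item Does the $\umv$ problem require $\Omega(n)$ probes when the memory has $O(n)$ bits?
\end{enumerate}

The known upper bounds over $\F_2$ come from the Four Russians method~\cite{ADKF} and its refinement by Williams~\cite{Williams}. Much better bounds hold over the Boolean semiring~\cite{LW,CKL}. Those data structures depend on the fact that a single one in a submatrix decides an OR, and this has no counterpart for parity.

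\subsection{New results on the rigidity of $\Upsilon$ and the complexity of the $\umv$ problem}

Our main theorem applies to rectangular matrices over any fixed finite field. Logarithms are in base two.

\begin{theorem}\label{thm:main}
For every finite field $\F_0$ there is a constant $C$ such that the following holds whenever $N=\min\{N_1,N_2\}$ is sufficiently large. Let $n=N_1N_2$ and
\[
r=n\cdot N^{-1/(\log\log N)^{C}}.
\]
There are a subspace $U\subseteq\F_0^{N_1\times N_2}$ of dimension at most $r$ and, for each $v\in\F_0^{N_2}$, a set $S_v$ of at most $r$ positions, such that for every $u\in\F_0^{N_1}$ the matrix $u\trans{v}$ agrees with a member of $U$ outside $S_v$.
\end{theorem}

The set $S_v$ does not depend on $u$. Hence, if we store the inner products of $M$ with a basis of $U$, then the entries of $M$ in $S_v$ determine every coordinate of $Mv$. This answers the first question positively and the second negatively.

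\begin{corollary}\label{cor:umv}
For some $r=n^{1-1/(\log\log n)^{O(1)}}$ we have $T(\Upsilon,r)\le r$, so $\Upsilon$ is not $(r,r+1)$-rigid. In the cell probe model, $n+r$ bits of memory and $2r$ bit probes suffice to compute $Mv$, and hence $\trans{u}Mv$.
\end{corollary}

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{@{}llll@{}}
\toprule
Model & Space & Query time & Reference\\
\midrule
Systematic linear & $n+r$ bits, $\sqrt n\le r\le n/4$ & $\Omega(n^{3/2}/r)$ bits & \cite{NR}\\
Cell probe & $\mathrm{poly}(n)$ & $O(n/\log n)$ words & \cite{ADKF}\\
Cell probe & $n^{1+\epsilon}$ & $O(n/\log^2 n)$ words & \cite{Williams}\\
Systematic linear & $n+n^{1-1/(\log\log n)^{O(1)}}$ bits & $n^{1-1/(\log\log n)^{O(1)}}$ bits & This work\\
\bottomrule
\end{tabular}
\caption{Bounds for the $\umv$ problem over $\F_2$, where $M$ has $n$ entries and a word has $\Theta(\log n)$ bits. The two middle rows also bound the running time.}
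\label{table:compare}
\end{table}

Table~\ref{table:compare} compares this with earlier work. Theorem~\ref{thm:main} also covers the Kronecker product of any two matrices with $N$ columns, however many rows they have, because every row of the product has rank one. It further applies to polynomial evaluation, that is, to the generator matrices of Reed--Muller codes of constant order.

\begin{corollary}\label{cor:poly}
Fix a finite field and a degree $d\ge2$. Evaluation of polynomials of degree at most $d$ in $N$ variables, given by their $n=\binom{N+d}{d}$ coefficients, has a systematic linear data structure with redundancy and query time $n^{1-1/(\log\log n)^{O(1)}}$.
\end{corollary}
\begin{proof}
The value at $x$ is $\trans{u}Mv$ for $u=(1,x)^{\otimes(d-1)}$ and $v=(1,x)$, where $M$ holds each coefficient in one fixed position and is zero elsewhere. This matrix has $(N+1)^d\le d!\,n$ entries, and Theorem~\ref{thm:main} applies.
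\end{proof}

We do not obtain a saving of $n^{\epsilon}$ for a constant $\epsilon$, and we make no claim about the running time of the query algorithm. The constant $C$ is very large and has not been optimized.

\subsection{Relationship to other work on rigidity}

Alman and Williams showed that Hadamard matrices are not rigid~\cite{AW}. Similar theorems followed for Fourier and circulant matrices~\cite{DL} and for Kronecker products of many small matrices~\cite{Alman21,Kivva}. Alman and Vassilevska Williams recently gave a data structure for the entries of a thin matrix product whose two factors are both known in advance~\cite{AVW}. These results concern polynomially many queries, whereas $\Upsilon$ has exponentially many, and it is a Kronecker product of just two factors, each containing every vector. On the lower bound side, Alman~\cite{Alman26} and Zhou and Li~\cite{ZL} recently gained a logarithmic factor for explicit square matrices at small target ranks.

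The proof borrows several known ideas. Lemma~\ref{lem:caching} is the coded caching scheme of Maddah-Ali and Niesen~\cite{MN}, in the product form of Yan, Cheng, Tang, and Chen~\cite{YCTC}, with one user for each query. Lemma~\ref{lem:kron} is the argument of~\cite{AW,Alman21,Kivva} combined with closure under products, as used in~\cite{DL}. Lemma~\ref{lem:fft} is the additive fast Fourier transform~\cite{Cantor,GG}. The monomials in Lemma~\ref{lem:operators} come from a design in the sense of Nisan and Wigderson~\cite{NW} and resemble bounded matching vector codes~\cite{DGY}. The congruence behind Proposition~\ref{prop:frobenius} is familiar from the work of Frankl and Wilson~\cite{FW}. We prove each of these in the form we need. The new ingredient is the reduction in Theorem~\ref{thm:step}.

\section{Non-Rigidity of Rank One Tensors of High Order}\label{sec:base}

In this section we treat tensor products of many short vectors. Later sections reduce Theorem~\ref{thm:main} to this case.

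From now on $\F$ is a field with $q$ elements and characteristic $p$. Queries are row vectors. We write $\row(B)$ for the row space of a matrix $B$, and $WB=\{wB: w\in W\}$ for a subspace $W$. For $S\subseteq I$, we identify $\F^S$ with the vectors in $\F^I$ that vanish outside $S$.

\begin{definition}[Easy Family]
A family of subspaces of $\F^I$ is $(\rho,\delta)$-easy if there is a subspace $U$ of dimension at most $\rho|I|$ such that each member of the family lies in $U+\F^S$ for some $S\subseteq I$ with $|S|\le\delta|I|$.
\end{definition}

We study the families
\[
\cT(\sigma,L,K)=\left\{x_1\otimes\cdots\otimes x_L\otimes\F^K \;:\; x_1,\ldots,x_L\in\F^\sigma\right\}.
\]
We call $\sigma$ the \emph{side} and $L$ the \emph{order}. Theorem~\ref{thm:main} concerns order one, since $v\otimes\F^K$ is the space of all $K\times\sigma$ matrices $u\trans{v}$ with a given $v$.

Easiness passes to direct sums. Suppose the coordinates are divided into fixed blocks, each carrying a $(\rho,\delta)$-easy family. Then the direct sums of one member from each block form a $(\rho,\delta)$-easy family: take the direct sum of the subspaces $U$ and the union of the sets $S$.

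\begin{lemma}\label{lem:caching}
For all integers $b,k\ge2$, the family $\cT(b,1,k^{q^b})$ is $(k/b,1/k)$-easy.
\end{lemma}
\begin{proof}
Index the standard basis $e_w$ of the last factor by the functions $w:\F^b\to\Z_k$. Let $1_y$ be the indicator function of $y\in\F^b$. Let $U$ be spanned by the vectors
\[
g_{w,c}=\sum_{y\,:\,w(y)=0} y\otimes e_{w+c1_y},
\]
over all $w$ and all nonzero $c\in\Z_k$. Its dimension is at most a $k/b$ fraction of the total.

For $x\in\F^b$ let $S=[b]\times\{w: w(x)=0\}$, which is a $1/k$ fraction of the coordinates. We check that $x\otimes e_{w'}\in U+\F^S$ for every $w'$. This is clear if $w'(x)=0$. Otherwise put $c=w'(x)$ and $w=w'-c1_x$. The term $y=x$ of $g_{w,c}$ is $x\otimes e_{w'}$, and all of its other terms lie in $\F^S$.
\end{proof}

The last dimension here is doubly exponential in $b$, so the lemma alone saves very little. For tensors of high order, however, the savings multiply.

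\begin{lemma}\label{lem:base}
Let $k=2^{50}$ and $K_*=k^{q^{2k^2}}$. For all $\sigma\ge k^2$ and $L\ge1$, the family $\cT(\sigma,L,K_*^L)$ is $(2^{-24L},2^{-24L})$-easy.
\end{lemma}
\begin{proof}
Divide $[\sigma]$ into blocks whose sizes $b$ lie between $k^2$ and $2k^2$. Each $k^{q^b}$ divides $K_*$. By Lemma~\ref{lem:caching} and direct sums, $\cT(\sigma,1,K_*)$ is $(1/k,1/k)$-easy, say with subspace $U$.

A member of $\cT(\sigma,L,K_*^L)$ therefore lies in a space $\bigotimes_{j=1}^L(U+\F^{S_j})$. Expand this into $2^L$ terms. In each term with at least $L/2$ factors equal to $U$, enlarge the other factors to the whole space. The sum of the enlarged terms does not depend on the member, and its relative dimension is at most $2^Lk^{-L/2}=2^{-24L}$. Each remaining term is supported on at most a $k^{-L/2}$ fraction of the coordinates, so their supports together have density at most $2^{-24L}$.
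\end{proof}

\section{Non-Rigidity of Evaluation and Interpolation}\label{sec:fft}

Our reduction passes between the values and the coefficients of polynomials. Hamming distance depends on the basis, so we must show that these changes of basis cost little. We will use the standard estimate
\begin{equation}\label{eq:binom}
\sum_{i\le\theta m}\binom mi\le 2^{2\sqrt\theta\,m}\qquad(0\le\theta\le1/2),
\end{equation}
which holds because the binary entropy of $\theta$ is at most $2\sqrt\theta$.

\begin{definition}[Depth]
A layer is a square matrix $I+\Theta$ in which every row of $\Theta$ has at most one nonzero entry, and no index is both a nonzero row and a nonzero column of $\Theta$. A matrix has depth $D$ if it is a product of at most $D$ layers and any number of permutation matrices and invertible diagonal matrices.
\end{definition}

The inverse of the layer $I+\Theta$ is the layer $I-\Theta$. Thus inverses and direct sums of matrices of depth $D$ have depth $D$.

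\begin{lemma}\label{lem:kron}
Let $0<\epsilon<1$, let $D\ge1$, and put $\nu=(\epsilon/3D)^4$. Let $B$ be a Kronecker product of $m$ matrices of depth $D$, possibly of different sizes, and suppose $B$ has $n$ rows. Then $B$ is the sum of a matrix of rank at most $2D\cdot2^{-\nu m}n$ and a matrix with at most $2^{\epsilon m}$ nonzero entries per row.
\end{lemma}
\begin{proof}
Put $\theta=(\epsilon/3D)^2$. First consider a Kronecker product of layers $I+\Theta_1,\ldots,I+\Theta_m$. Define the height of an index $(a_1,\ldots,a_m)$ to be the number of $i$ for which row $a_i$ of $\Theta_i$ is nonzero. Let $\mu$ be the average height. A nonzero entry in row $a$ lies in a column obtained by choosing some $j$ of these coordinates and replacing each $a_i$ by the unique column in which row $a_i$ of $\Theta_i$ is nonzero. This lowers the height by exactly $j$.

Erase the rows of height above $\mu+\theta m$ and the columns of height below $\mu-\theta m$. By Hoeffding's inequality, this is a change of rank at most $2e^{-2\theta^2m}n\le2\cdot2^{-\nu m}n$. The surviving entries have $j\le2\theta m$. By~\eqref{eq:binom}, each row keeps at most $2^{3\sqrt\theta m}=2^{\epsilon m/D}$ of them.

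In general, $B$ is a product of $D$ such Kronecker products, interleaved with permutation and diagonal matrices. Replace the $D$ factors by their sparse parts one at a time. The ranks of the changes add, and the bounds on row sparsity multiply.
\end{proof}

For $G\subseteq\F$, let $V_G$ be the matrix that takes the coefficients of a polynomial of degree less than $|G|$ to its values on $G$.

\begin{lemma}\label{lem:fft}
If $G$ is a coset of an additive subgroup of $\F$, then $V_G$ has depth $2p^3\log^2q$.
\end{lemma}
\begin{proof}
Let $|G|=p^j$. We prove the bound $2p^3j^2$ by induction, the case $j=0$ being trivial. Divide $G$ into $p$ cosets of a subgroup $G'$. The polynomial $\phi(y)=\prod_{g\in G'}(y-g)$ is additive. So it involves only the monomials $y^{p^i}$ with $i\le j-1$, and it takes distinct constant values on distinct cosets of $G'$.

We first write the input as $f=\sum_{i<p}f_i\phi^i$ with $\deg f_i<p^{j-1}$. For $j=1$ there is nothing to do. For $j\ge2$ this takes $p-1$ long divisions by $\phi$, performed in place. A step of long division keeps the current coefficient as a coefficient of the quotient and subtracts multiples of it from $j-1$ other positions, each at least $p^{j-2}$ places lower. Hence $p^{j-2}$ consecutive steps can be carried out with $j-1$ layers, one for each lower monomial of $\phi$. All the divisions together use at most $p^3j$ layers.

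On the coset where $\phi=c$, the polynomial $f$ agrees with $\sum_ic^if_i$. The map that produces these $p$ polynomials is a direct sum of invertible $p\times p$ matrices, and it has depth $p^2$ by Gaussian elimination. We finish by evaluating the $p$ polynomials in parallel. The total depth is at most $p^3j+p^2+2p^3(j-1)^2\le2p^3j^2$.
\end{proof}

\section{Trading Side for Order}\label{sec:step}

We now show that a family of large side is easy if a family of much smaller side and higher order is easy. The following parameters are fixed throughout the section.
\begin{itemize}
\item $0<\epsilon<1$, the integer $P\ge2/\epsilon^2$ is a power of $p$, and $H=2P-1$.
\item $1/\gamma\ge32$ is a power of $p$, and $\kappa=2+1/\gamma$.
\item The field size satisfies $q\ge8P/\gamma^5$.
\item $D\ge4p^3\log^2q$ is an integer, and $\nu=(\epsilon/3D)^4$.
\end{itemize}

\begin{theorem}\label{thm:step}
Let $h,L,K$ be positive integers, and put
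\[
h^+=P\left(h+\ceil{\epsilon h}\right),\qquad L'=P\left(L-\ceil{\epsilon L}+1\right),\qquad m=hHL.
\]
If $\cT(\kappa^h,L',K)$ is $(\rho,\delta)$-easy, then $\cT(\kappa^{h^+},L,K^+)$ is $(\rho^+,\delta^+)$-easy for some $K^+\le2^{q^3m}K$, where
\begin{align*}
\rho^+&=2^{-\epsilon^2m/4}+2^{4\sqrt\gamma\,m}\left(2D\cdot2^{-\nu m}+2^{HL}\rho\right),\\
\delta^+&=2^{(4\sqrt\gamma+\epsilon)m+HL}\,\delta.
\end{align*}
\end{theorem}

\paragraph{Proof outline for Theorem~\ref{thm:step}.}
Let $\sigma=\kappa^{h^+}$ and consider $L=1$. A query space is the row space of a block matrix $[\,x_1I\mid\cdots\mid x_\sigma I\,]$. We first write $x_\ell I=A_\ell-R_\ell$ for suitable operators depending on $x$. The rows of $[\,A_1\mid\cdots\mid A_\sigma\,]$ lie in a small subspace that does not depend on $x$. After fixed changes of basis, each error $R_\ell$ breaks into independent queries of side $\kappa^h$.

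So far this only shortens the vectors. To raise the order, we take $H$ commuting copies of the construction and combine them with an elementary symmetric polynomial. In characteristic $p$ all mixed terms vanish, and every remaining error is a product of exactly $P$ errors. Such a product breaks into tensors of order $P$. The main term still lies in a small fixed subspace, because $\sigma$ is somewhat larger than $\kappa^{hP}$. Finally, Section~\ref{sec:fft} lets us undo the changes of basis.

\paragraph{Preliminaries.}
The cancellation is the following identity. Let $e_P$ be the elementary symmetric polynomial of degree $P$ in $H$ variables.

\begin{proposition}\label{prop:frobenius}
Over $\F$ we have $e_P(x+r_1,\ldots,x+r_H)=x^P+e_P(r_1,\ldots,r_H)$.
\end{proposition}
\begin{proof}
On the left, a product of $j$ distinct variables $r_i$ has coefficient $\binom{2P-1-j}{P-j}x^{P-j}$. For $j=P$ this is $1$. For $j<P$ we have $(1+z)^{2P-1-j}=(1+z^P)(1+z)^{P-1-j}$. The coefficient of $z^{P-j}$ in this product is $1$ if $j=0$, and is $0$ otherwise.
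\end{proof}

We also need two matrices. Put $s=\gamma q$ and $d=(1-\gamma)s$. These are integers, and
\[
\kappa s=(1+2\gamma)q,\qquad \kappa d\ge q.
\]
Fix an additive subgroup $G\subseteq\F$ of size $s$. Given a function $f:\F^*\to\F$, set $f(0)=0$ and regard $f$ as a polynomial of degree less than $q$. There is a unique way to write
\[
f(y)=\sum_{\tau=0}^{\kappa-1}y^{d\tau}f_\tau(y),\qquad\deg f_\tau<d.
\]
Let $B_G$ be the $\kappa s\times(q-1)$ matrix that takes the values of $f$ on $\F^*$ to the values of all the $f_\tau$ on $G$. Let $B_\F$ be the $\kappa q\times(q-1)$ matrix that evaluates them on all of $\F$ instead. Both maps are injective.

Each of $B_G$ and $B_\F$ consists of some of the columns of a square matrix of depth $D$. To see this, pad the input with zeros to the length of the output. Apply $V_\F^{-1}$ to the first $q$ coordinates, permute the coefficients into $\kappa$ zero-padded blocks, and apply $V_G$ or $V_\F$ to each block. Lemma~\ref{lem:fft} bounds the depth.

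\subsection{The operators $A_\ell$ and $R_\ell$}

Let $\mathcal{E}$ be the collection of sets $E\subseteq[h]$ with $|E|\le\gamma h$. In what follows, $\tau$ ranges over $\{0,\ldots,\kappa-1\}^h$.

\begin{lemma}\label{lem:operators}
Let $\sigma=\kappa^{h^+}$. There is a set $X$ with $|X|\le2^{q^3h}$, and there are $X\times X$ matrices $\Pi_{\ell,\tau}$ and matrices $B_{\ell,E}$ with column set $X$, for $\ell\in[\sigma]$ and $E\in\mathcal E$, with the following properties.
\begin{enumerate}
\item[(a)] $B_{\ell,E}$ has at most $2^{2\sqrt\gamma h}|X|$ rows, divided into fixed groups of size $\kappa^h$. Up to the order of its rows and columns, it is the Kronecker product of an identity matrix with $h$ matrices from $\{B_G,B_\F\}$. In particular, $\row(B_{\ell,E})=\F^X$.
\item[(b)] For every $x\in\F^\sigma$ there are diagonal matrices $\Psi_\tau$, the same for all $\ell$, such that
\[
A_\ell=\sum_\tau\Psi_\tau\Pi_{\ell,\tau}\qquad\text{and}\qquad R_\ell=A_\ell-x_\ell I
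\]
satisfy
\[
\row(R_\ell)\subseteq\sum_{E\in\mathcal E}W_{\ell,E}\,B_{\ell,E}.
\]
Here $W_{\ell,E}$ depends on $x$, and it is spanned by one vector supported on each group.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A code.} Let $\Sigma$ be an alphabet of size $11/\gamma^3$, and put $a=\gamma^3sh/2$. We choose words $w_1,\ldots,w_\sigma\in\Sigma^{[h]\times[d]}$ so that any two agree in fewer than $a$ positions. By the Chernoff bound, a random word agrees with a given word in at least $a$ positions with probability at most
\[
\left(\frac{e\,dh}{a|\Sigma|}\right)^{a}\le\left(\frac{2e}{11}\right)^{a}\le2^{-a}.
\]
Also $\log\sigma\le2Ph\log\kappa\le4Ph/\gamma\le\gamma^4qh/2=a$. Hence the words can be chosen greedily. Let $\alpha_i(\ell,\ell')$ be the number of $j\in[d]$ with $w_\ell(i,j)=w_{\ell'}(i,j)$. Then $\alpha_i(\ell,\ell)=d$, and $\sum_i\alpha_i(\ell,\ell')<a$ for $\ell'\ne\ell$.

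\medskip\noindent\emph{Monomials.} Let $X=(\F^*)^{[h]\times[d]\times\Sigma}$, so that $\log|X|\le hd|\Sigma|\log q\le q^3h$. Define nowhere zero functions on $X$ by
\[
\chi_{\ell,\tau}(z)=\prod_{i\in[h]}\prod_{j\in[d]}z_{i,j,w_\ell(i,j)}^{\ \tau_i}.
\]
Now fix $\ell$. For $y\in(\F^*)^h$, let $y\cdot z$ be obtained from $z$ by multiplying each coordinate $(i,j,w_\ell(i,j))$ by $y_i$. This is a free action of $(\F^*)^h$ on $X$, and for every $\ell'$,
\begin{equation}\label{eq:action}
\chi_{\ell',\tau}(y\cdot z)=\chi_{\ell',\tau}(z)\prod_iy_i^{\tau_i\alpha_i(\ell,\ell')}.
\end{equation}
Choose one representative $z$ from each orbit.

\medskip\noindent\emph{The fixed matrices.} Let $f\in\F^X$ and let $z$ be a representative. Extend the function $y\mapsto f(y\cdot z)$ by zero to $\F^h$, and regard it as a polynomial with individual degrees less than $q$. Write it uniquely as
\[
\sum_\tau f_{z,\tau}(y)\prod_iy_i^{d\tau_i},
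\]
where each $f_{z,\tau}$ has individual degrees less than $d$. Define
\[
(\Pi_{\ell,\tau}f)(y\cdot z)=\frac{f_{z,\tau}(y)}{\chi_{\ell,\tau}(z)}.
\]
Taking $\ell'=\ell$ in~\eqref{eq:action} gives
\begin{equation}\label{eq:identity}
\sum_\tau\diag(\chi_{\ell,\tau})\,\Pi_{\ell,\tau}=I.
\end{equation}

For $E\in\mathcal E$, let $G_E=\{\zeta\in\F^h:\zeta_i\in G\text{ for all }i\notin E\}$. Let $B_{\ell,E}$ take $f$ to the list of values $f_{z,\tau}(\zeta)$, over all representatives $z$, all $\zeta\in G_E$, and all $\tau$. A group consists of the $\kappa^h$ rows with a given pair $(z,\zeta)$. On each orbit, this map is the Kronecker product of $B_\F$ in the coordinates of $E$ and $B_G$ in the other coordinates. The ratio of rows to columns is
\[
\left(\frac{\kappa s}{q-1}\right)^h\gamma^{-|E|}\le\left((1+2\gamma)(1+\gamma)\gamma^{-\gamma}\right)^h\le2^{2\sqrt\gamma h},
\]
where the last step uses $\gamma\le1/32$. This proves (a).

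\medskip\noindent\emph{The error.} Given $x$, put $\Psi_\tau=\diag\left(\sum_{\ell'}x_{\ell'}\chi_{\ell',\tau}\right)$. By~\eqref{eq:identity}, the terms with $\ell'=\ell$ contribute exactly $x_\ell I$ to $A_\ell$. So~\eqref{eq:action} gives
\[
(R_\ell f)(y\cdot z)=\sum_\tau g_{z,\tau}(y)f_{z,\tau}(y),\qquad
g_{z,\tau}(y)=\sum_{\ell'\ne\ell}x_{\ell'}\frac{\chi_{\ell',\tau}(z)}{\chi_{\ell,\tau}(z)}\prod_iy_i^{\tau_i\alpha_i(\ell,\ell')}.
\]
Every monomial of $g_{z,\tau}$ has total degree at most $\kappa a\le\gamma^2sh$. Thus the set of coordinates in which its exponent exceeds $\gamma s$ belongs to $\mathcal E$. Sort the monomials according to this set, writing $g_{z,\tau}=\sum_{E\in\mathcal E}g^E_{z,\tau}$.

For $i\notin E$, the polynomial $\sum_\tau g^E_{z,\tau}f_{z,\tau}$ has degree less than $\gamma s+d=|G|$ in $y_i$. By interpolation, each of its values on $\F^h$ is a fixed linear combination of its values on $G_E$. Therefore every row of $R_\ell$ is a linear combination of the functionals
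\[
f\longmapsto\sum_\tau g^E_{z,\tau}(\zeta)\,f_{z,\tau}(\zeta)\qquad(E\in\mathcal E,\ \zeta\in G_E).
\]
Such a functional is the vector $(g^E_{z,\tau}(\zeta))_\tau$, placed on the group $(z,\zeta)$, multiplied by $B_{\ell,E}$. Letting $W_{\ell,E}$ be the span of these vectors proves (b).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:step}}

Take the objects of Lemma~\ref{lem:operators} and let $K^+=|X|^{HL}K\le2^{q^3m}K$. The coordinate set of $\cT(\sigma,L,K^+)$ is
\[
\Omega=\left([\sigma]\times X^H\right)^L\times[K].
\]
We build the required subspace as a sum $U_1+U_2+U_3$.

\paragraph{One tensor factor.}
The map $x\mapsto x^P$ is a bijection of $\F$, so every vector in $\F^\sigma$ has the form $\hat x=(x_1^P,\ldots,x_\sigma^P)$. Apply Lemma~\ref{lem:operators}(b) to $x$. For a matrix $A$ on $\F^X$, let $A^{(i)}$ denote its action on the $i$th factor of $(\F^X)^{\otimes H}$. Operators on different factors commute, so Proposition~\ref{prop:frobenius} gives
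\begin{equation}\label{eq:split}
x_\ell^PI=e_P\left(A_\ell^{(1)},\ldots,A_\ell^{(H)}\right)-e_P\left(R_\ell^{(1)},\ldots,R_\ell^{(H)}\right).
\end{equation}
Write $[Y_\ell]_\ell$ for the block matrix $[\,Y_1\mid\cdots\mid Y_\sigma\,]$. The space $\hat x\otimes\F^{X^H}$ is the row space of $[x_\ell^PI]_\ell$.

Since $\Psi_\tau$ does not depend on $\ell$, the first term of~\eqref{eq:split} contributes the block matrix
\[
\sum_{\substack{\beta\subseteq[H]\\|\beta|=P}}\ \sum_{(\tau^i)_{i\in\beta}}\ \Bigl(\prod_{i\in\beta}\Psi_{\tau^i}^{(i)}\Bigr)\Bigl[\prod_{i\in\beta}\Pi_{\ell,\tau^i}^{(i)}\Bigr]_\ell .
\]
There are at most $4^P\kappa^{hP}$ bracketed matrices. Each has $|X|^H$ rows, and none depends on $x$. Let $V$ be the sum of their row spaces. Because $\kappa\ge8$, its relative dimension in $\F^{[\sigma]\times X^H}$ is at most
\[
4^P\kappa^{hP}/\sigma=4^P\kappa^{-P\ceil{\epsilon h}}\le2^{-\epsilon Ph}.
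\]
Accounting for the second term of~\eqref{eq:split}, we obtain
\begin{equation}\label{eq:onefactor}
\hat x\otimes\F^{X^H}\subseteq V+\sum_{|\beta|=P}J_\beta(x),\qquad
J_\beta(x)=\bigoplus_{\ell\in[\sigma]}\row\Bigl(\prod_{i\in\beta}R_\ell^{(i)}\Bigr).
\end{equation}

\paragraph{All tensor factors.}
Consider a member of $\cT(\sigma,L,K^+)$. Apply~\eqref{eq:onefactor} to each of its $L$ vectors and expand the tensor product.

Let $U_1$ be the sum of all product spaces that have $V$ in $\ceil{\epsilon L}$ of the $L$ places and the whole space elsewhere. It contains every term of the expansion with at least $\ceil{\epsilon L}$ factors $V$. Using $\epsilon^2P\ge2$ and $m\le2PhL$, we get
\[
\dim U_1\le2^{L-\epsilon^2PhL}|\Omega|\le2^{-\epsilon^2m/4}|\Omega|.
\]

Every other term has at least $L-\ceil{\epsilon L}+1$ factors of the form $J_\beta$. Keep exactly that many of them, and enlarge the remaining factors to the whole space. The term is then contained in
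\begin{equation}\label{eq:term}
\bigoplus_{\ell_1,\ldots,\ell_L}\Bigl(\bigotimes_{(j,i)\in[L]\times[H]}Y_{j,i}\Bigr)\otimes\F^K
\end{equation}
for a set $\cA\subseteq[L]\times[H]$ of size exactly $L'$. Here $Y_{j,i}=\F^X$ if $(j,i)\notin\cA$. If $(j,i)\in\cA$, then $Y_{j,i}=\row(R_{\ell_j})$, with $R_{\ell_j}$ built from the $j$th vector.

\paragraph{Changing basis.}
For a tuple $\bE=(E_{j,i})\in\mathcal E^{[L]\times[H]}$, define the block diagonal matrix
\[
B_\bE=\bigoplus_{\ell_1,\ldots,\ell_L}\Bigl(\bigotimes_{(j,i)}B_{\ell_j,E_{j,i}}\Bigr)\otimes I_K .
\]
It has column set $\Omega$, and it depends neither on the query nor on $\cA$. By~\eqref{eq:binom} there are at most $2^{2\sqrt\gamma m}$ tuples, and by Lemma~\ref{lem:operators}(a) each $B_\bE$ has at most $2^{2\sqrt\gamma m}|\Omega|$ rows. If $n_\bE$ is its number of rows, then
\begin{equation}\label{eq:rows}
\sum_\bE n_\bE\le2^{4\sqrt\gamma m}|\Omega|.
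\end{equation}

In~\eqref{eq:term}, apply Lemma~\ref{lem:operators}(b) to the factors in $\cA$, and write the other factors as $\row(B_{\ell_j,\emptyset})$. This shows that~\eqref{eq:term} lies in a sum of spaces $W_{\cA,\bE}B_\bE$, with at most one for each $\bE$.

To describe $W_{\cA,\bE}$, divide the rows of $B_\bE$ into blocks. A block is specified by $\ell_1,\ldots,\ell_L$, by one group for each factor in $\cA$, and by one row for each factor outside $\cA$. This partition does not depend on the query, and each block has $(\kappa^h)^{L'}K$ elements. The space $W_{\cA,\bE}$ is a direct sum over the blocks. Its summand on a block is the tensor product of $\F^K$ with the $L'$ vectors attached to the chosen groups, which is a member of $\cT(\kappa^h,L',K)$.

By hypothesis and direct sums, we conclude that
\[
W_{\cA,\bE}\subseteq U_{\cA,\bE}+\F^{S_{\cA,\bE}},\qquad\dim U_{\cA,\bE}\le\rho\,n_\bE,\qquad|S_{\cA,\bE}|\le\delta\,n_\bE,
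\]
where $U_{\cA,\bE}$ does not depend on the query. Put $U_2=\sum_{\cA,\bE}U_{\cA,\bE}B_\bE$. There are at most $2^{HL}$ sets $\cA$, so~\eqref{eq:rows} gives
\[
\dim U_2\le2^{4\sqrt\gamma m+HL}\rho\,|\Omega|.
\]

\paragraph{Returning to the standard basis.}
It remains to cover the spaces $\F^{S_{\cA,\bE}}B_\bE$. By Lemma~\ref{lem:operators}(a), after reordering, $B_\bE$ is block diagonal, and each block is a Kronecker product of $m$ matrices from $\{B_G,B_\F\}$. Each block thus consists of some of the columns of a Kronecker product of $m$ matrices of depth $D$. Lemma~\ref{lem:kron}, applied block by block, gives $B_\bE=B'_\bE+B''_\bE$, where $B'_\bE$ has rank at most $2D\cdot2^{-\nu m}n_\bE$ and $B''_\bE$ has at most $2^{\epsilon m}$ nonzero entries per row.

Put $U_3=\sum_\bE\row(B'_\bE)$. By~\eqref{eq:rows},
\[
\dim U_3\le2^{4\sqrt\gamma m}\cdot2D\cdot2^{-\nu m}|\Omega|.
\]
Let $S$ be the union, over all $\cA$ and $\bE$, of the supports of the rows of $B''_\bE$ indexed by $S_{\cA,\bE}$. Then $\F^{S_{\cA,\bE}}B_\bE\subseteq U_3+\F^S$, and
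\[
|S|\le2^{HL}\cdot2^{\epsilon m}\cdot\delta\sum_\bE n_\bE\le\delta^+|\Omega|.
\]
The query space lies in $U_1+U_2+U_3+\F^S$. The three subspaces do not depend on the query, and their dimensions add up to at most $\rho^+|\Omega|$. \qed

\section{Upper Bounds for the $\umv$ Problem}\label{sec:main}

We iterate Theorem~\ref{thm:step} until the side is $\kappa$, and then use Lemma~\ref{lem:base}. The product of the order and the logarithm of the side stays the same up to a constant factor, so every level saves a comparable amount. The parameters can be chosen consistently because $D$ needs to be only polylogarithmic in $q$. This lets us make the loss $\sqrt\gamma$ much smaller than the saving $\nu$.

\subsection{Proof of Theorem~\ref{thm:main}}

\paragraph{Parameters.}
Let $p$ be the characteristic of $\F_0$. Implied constants depend only on $\F_0$. Put
\[
\lambda=\ceil{\log\log N},\qquad\epsilon=\frac1{2\lambda},\qquad D=\lambda,\qquad\nu=\left(\frac{\epsilon}{3D}\right)^4=(6\lambda^2)^{-4}.
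\]
Let $P$ and $1/\gamma$ be the least powers of $p$ with $P\ge32/\nu$ and $1/\gamma\ge(640\lambda/\nu)^2$. Let $\F$ be the smallest extension of $\F_0$ of size $q\ge8P/\gamma^5$. The quantities $P$, $\kappa$, and $q$ are all $\lambda^{O(1)}$. For large $N$ we therefore have $D\ge4p^3\log^2q$, and all the conditions of Section~\ref{sec:step} hold. We also have $\kappa\ge k^2$, where $k=2^{50}$ as in Lemma~\ref{lem:base}. Define
\[
\Gamma=\log K_*+10\lambda q^3+5\log\kappa=\lambda^{O(1)}.
\]
Let $\Lambda$ be the largest integer for which $Z=P^\Lambda$ satisfies $\Gamma Z\le\frac12\log N$. Then
\begin{equation}\label{eq:Z}
1\le\Lambda\le\lambda\qquad\text{and}\qquad Z\ge\frac{\log N}{2P\Gamma}=\frac{\log N}{\lambda^{O(1)}}.
\end{equation}

\paragraph{The levels.}
Set $L_0=1$ and $h_\Lambda=1$, and for $0\le j<\Lambda$ let
\[
L_{j+1}=P\left(L_j-\ceil{\epsilon L_j}+1\right),\qquad h_j=P\left(h_{j+1}+\ceil{\epsilon h_{j+1}}\right).
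\]
We have $(1-\epsilon)PL_j\le L_{j+1}\le PL_j$ and $\epsilon\Lambda\le1/2$, so $P^j/2\le L_j\le P^j$. Similarly, $h_j\ge P^{\Lambda-j}$ and $h_j\le Ph_{j+1}(1+\epsilon+1/h_{j+1})$, which gives
\[
h_j\le P^{\Lambda-j}\exp\Bigl(\epsilon\Lambda+\sum_{i\ge0}P^{-i}\Bigr)\le5P^{\Lambda-j}.
\]
It follows that $m_j=h_{j+1}HL_j$ lies between $Z/2$ and $10Z$. We record three sums:
\begin{equation}\label{eq:sums}
\sum_{j<\Lambda}4\sqrt\gamma\,m_j\le\frac{\nu Z}{16},\qquad\sum_{j<\Lambda}\epsilon m_j\le5Z,\qquad\sum_{i<j}HL_i\le4P^j .
\end{equation}

By Lemma~\ref{lem:base}, the family $\cT(\kappa,L_\Lambda,K_*^{L_\Lambda})$ is $(2^{-12Z},2^{-12Z})$-easy. Apply Theorem~\ref{thm:step} with $(h,L)=(h_{j+1},L_j)$ for $j=\Lambda-1,\ldots,0$. The conclusion is that $\cT(\sigma,1,K)$ is $(\rho,\delta)$-easy, where $\sigma=\kappa^{h_0}$ and
\[
\log(\sigma K)\le5Z\log\kappa+Z\log K_*+10\Lambda q^3Z\le\Gamma Z\le\tfrac12\log N.
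\]
Unrolling the recurrence for $\delta$ and using~\eqref{eq:sums},
\[
\delta\le2^{\nu Z/16+5Z+4Z-12Z}\le2^{-2Z}.
\]
In the same way,
\[
\rho\le\sum_{j<\Lambda}2^{\nu Z/16+4P^j}\left(2^{-\epsilon^2Z/8}+2D\cdot2^{-\nu Z/2}\right)+2^{\nu Z/16+4Z-12Z}.
\]
For $j<\Lambda$ we have $4P^j\le4Z/P\le\nu Z/8$. Since also $\epsilon^2/8\ge\nu/2$, we get
\[
\rho\le4\lambda^2\cdot2^{-\nu Z/4}.
\]

\paragraph{Tiling the matrix.}
Pack the $N_1\times N_2$ grid with disjoint blocks of $K$ rows and $\sigma$ columns. Both $K$ and $\sigma$ are at most $\sqrt N$, so at most $2n/\sqrt N$ positions are left over. Put all of these in $S_v$. The restriction of $u\trans{v}$ to a block lies in $v'\otimes\F^K$, where $v'$ is the corresponding piece of $v$. By direct sums, there are an $\F$-subspace $U'$ of dimension at most $\rho n$ and sets $S_v$ of size at most $(\delta+2/\sqrt N)n$ with $u\trans{v}\in U'+\F^{S_v}$ for all $u$ and $v$.

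\paragraph{Descending to $\F_0$.}
Let $\pi:\F\to\F_0$ be an $\F_0$-linear map that is the identity on $\F_0$, and apply it entry by entry. It fixes every matrix over $\F_0$ and never enlarges a support. So $U=\pi(U')$ satisfies $u\trans{v}\in U+\F_0^{S_v}$ for all $u,v$ over $\F_0$, and its dimension over $\F_0$ is at most $\rho n\log q$. By~\eqref{eq:Z}, both $\rho\log q$ and $\delta+2/\sqrt N$ are at most $N^{-1/(\log\log N)^C}$ for a suitable constant $C$ and all large $N$. \qed

\begin{remark}[The remaining gap]
Every level multiplies $K$ by more than the total factor saved, and the number of levels grows with $N$. For this reason the proof stops short of a polynomial saving. For $r=n/4$, the value of $T(\Upsilon,r)$ lies between $\Omega(\sqrt n)$ and $n^{1-1/(\log\log n)^{O(1)}}$. We leave open whether it is at most $n^{1-\epsilon}$ for a constant $\epsilon>0$.
\end{remark}

\end{document}
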